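\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{exm}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\M}{\mathsf{M}}
\newcommand{\J}{\mathsf{J}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Spec}{Spec}

\title[Boundedness of monotone Hamiltonian actions]{Boundedness theorems for Hamiltonian circle actions on monotone symplectic manifolds}
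\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(\M,\omega)$ be a compact symplectic manifold of dimension $2n$ with $\cc_1=[\omega]$ and a Hamiltonian action of a circle or a torus. We prove that the total Betti number of $\M$ is bounded in terms of $n$ and of the largest total Betti number of the fixed set in a single level of the moment map. In particular, if the moment map is injective on the fixed points, their number is bounded in terms of $n$ alone. In this case all the isotropy weights are obtained from the $n$ weights at the minimum by applying one of finitely many integer matrices. No positivity or GKM condition is needed.

With no assumption on the fixed set, we prove that the moment polytope $\Delta$ satisfies $-\Delta\subset K_n\Delta$ for an explicit constant $K_n$. Hence, once the orders of the finite stabilizers are bounded, there are finitely many moment polytopes in each dimension. The proofs use the orbifold quantum cohomology of the quotient of $\M$ by a cyclic group of large prime order.
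\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Koll\'ar, Miyaoka and Mori \cite{KMM}, the smooth Fano varieties of a given dimension form a bounded family. Their symplectic counterparts are the compact \emph{monotone} manifolds, i.e.\ those with $\cc_1=[\omega]$, and these are not bounded \cite{FP}. One expects part of the boundedness to return in the presence of a Hamiltonian action.

By a \textbf{monotone Hamiltonian $T$-space} we mean a compact connected symplectic manifold $(\M,\omega)$ with $\cc_1=[\omega]$, together with an effective Hamiltonian action of a torus $T$ of positive dimension. We normalize the moment map $\psi$ so that
\begin{equation}\label{wsf}
\psi(F)=-(\text{sum of the weights at }F)
\end{equation}
for every component $F$ of the fixed set. Up to scaling, this class contains all Hamiltonian actions with a minimal number of fixed points \cite{T}.

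For circle actions with isolated fixed points, Godinho and Sabatini \cite{GS} gave an algorithm which produces finitely many vector spaces containing the possible isotropy weights. It takes the number of fixed points as an input. It also requires either a positivity condition or a prescribed bound on the sums of the weights. This leads to the following question.

\begin{question}\label{q}
For monotone Hamiltonian $T$-spaces of a given dimension, are there a priori bounds on the number of fixed points, on the weights and on the moment map image?
\end{question}

Closely related questions are posed in \cite[Question 1]{GLS} and \cite[Questions (A)--(C)]{KSZ}. In arbitrary dimension, answers were known for torus actions of special types: toric actions, by the results of Hensley and Lagarias--Ziegler on lattice polytopes \cite{He,LZ}, and tall actions of complexity one \cite{CSS}. Recently Konstantis, Sabatini and Zoller \cite{KSZ} treated GKM$_3$ actions, for which any three weights at a fixed point are linearly independent. They bound the Chern numbers, and the weights of a maximal extension of the GKM graph, in terms of the dimension \emph{and the Euler characteristic}.

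In this paper a circle action is enough, and the Euler characteristic is one of the quantities that we bound. Define the \textbf{multiplicity} of a monotone Hamiltonian $T$-space to be
$$
\max_{c}\ \dim H^*\big(\M^T\cap\psi^{-1}(c);\Q\big).
$$
For isolated fixed points this is the largest number of fixed points with the same sum of weights. It equals $1$ exactly when the anticanonical bundle is \emph{fine} in the sense of Hattori \cite{Ha}. This holds for toric manifolds, for coadjoint orbits with the action of a maximal torus, for generic subcircles of these actions, and whenever the number of fixed points is minimal \cite{T}.

\begin{theorem}\label{betti}
For all positive integers $n$ and $\mu$ there is a constant $C(n,\mu)$ such that every monotone Hamiltonian $T$-space of dimension $2n$ and multiplicity at most $\mu$ satisfies
$$
\dim H^*(\M;\Q)\leq C(n,\mu).
$$
In particular, if $\psi$ is injective on $\M^T$, the number of fixed points is bounded in terms of $n$ alone.
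\end{theorem}

The weights themselves cannot be bounded, since a torus has infinitely many subcircles. The next result shows that they nevertheless behave as if every action were the restriction of one of finitely many actions of tori of dimension at most $n$.

\begin{theorem}\label{weights}
For all $n$ and $\mu$ there is a constant $C'(n,\mu)$ with the following property. Let $\M$ be a monotone Hamiltonian $T$-space of dimension $2n$, with isolated fixed points and multiplicity at most $\mu$. Let $w_1,\dots,w_n$ be the weights at a fixed point which is mapped to a vertex of $\psi(\M)$. Then every weight at every fixed point has the form
$$
k_1w_1+\dots+k_nw_n,\qquad k_j\in\Z,\quad |k_j|\leq C'(n,\mu).
$$
\end{theorem}

Together, the two theorems say that the whole list of weights is obtained from $(w_1,\dots,w_n)$ by applying one of finitely many integer matrices. Likewise $\psi(\M)$ is a linear image of one of finitely many lattice polytopes in $\R^n$.

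Our third result makes no assumption on the fixed set, and its constants are explicit. Set $K_n=(4n)^{n\cdot n!}$.

\begin{theorem}\label{polytope}
Let $\M$ be any monotone Hamiltonian $T$-space of dimension $2n$.
\begin{itemize}
\item[(i)] The polytope $\Delta=\psi(\M)$ satisfies $-\Delta\subset K_n\Delta$.
\item[(ii)] Suppose that $T=S^1$. Let $w_1,\dots,w_r$ be the nonzero weights at the minimum, and put $W=(K_n+1)(w_1+\dots+w_r)$. Then every weight has absolute value at most $W$, and $\psi$ has at most $4(12W)^r/(w_1\cdots w_r)$ critical values.
\end{itemize}
\end{theorem}

\begin{corollary}\label{finite}
Fix positive integers $n$, $s$ and $\mu$, and consider the monotone Hamiltonian $T$-spaces of dimension $2n$.
\begin{itemize}
\item[(i)] Those whose finite stabilizers have order at most $s$ have, up to automorphisms of $T$, finitely many moment polytopes and sets of weights.
\item[(ii)] Those with isolated fixed points and multiplicity at most $\mu$ which satisfy one of the following conditions lie in finitely many complex cobordism classes:
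\begin{itemize}
\item[a)] the finite stabilizers have order at most $s$;
\item[b)] $T=S^1$ and $|w/w'|\leq s$ for any two weights $w,w'$;
\item[c)] the action is GKM$_3$.
\end{itemize}
\end{itemize}
\end{corollary}

Theorem~\ref{weights} and Corollary~\ref{finite}(i) give two answers, without any GKM assumption, to Question (B) of \cite{KSZ} on the size of the moment map image. We do not settle their Question (A) in general. Namely, we do not know whether the multiplicity is bounded in terms of $n$ when the fixed points are isolated, and we bound the Chern numbers only in the cases of Corollary~\ref{finite}(ii). The constants in Theorems~\ref{betti} and \ref{weights} come from a compactness argument and are not explicit.

Our tool is the orbifold quantum cohomology \cite{CR2} of $[\M/\Z_\ell]$, where $\Z_\ell\subset S^1$ and $\ell$ is a large prime. An element of $\Z_\ell$ which rotates the normal bundle of the minimum by small positive angles gives a class of small degree. When this class is invertible, the rotation angles at all the other fixed components are constrained. By Diophantine approximation there are many such elements, and a comparison with Parseval's identity gives the bounds.

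Several ingredients have precedents. Proposition~\ref{seidel} is a fractional version of the invertibility of the Seidel element \cite{Se,MT}, which was extended to orbifolds by Tseng and Wang \cite{TW}; we prove directly the case that we need. Our degree filtration is related to the Floer-theoretic filtrations of Ritter and \v{Z}ivanovi\'c \cite{RZ}. Recurrence and products of orbits with additive index were applied to pseudo-rotations in \cite{GG,CGG}. The Diophantine step in Theorem~\ref{polytope}(i) follows Hensley's idea \cite{He}, and the use of limits of subgroups of a torus in such finiteness problems goes back to Lawrence \cite{La}. Gromov--Witten theory was applied in a different way to Hamiltonian GKM spaces by Holmes \cite{Ho}.

The paper is organized as follows. Section~\ref{BM} collects the facts that we use about Hamiltonian actions and orbifold quantum cohomology. In Section~\ref{inv} we compute the one Gromov--Witten invariant that we need. Section~\ref{image} contains the proof of Theorem~\ref{polytope}. In Section~\ref{branches} we associate an affine curve to the action and study its branches at infinity. These are used in Section~\ref{count} to prove Theorem~\ref{betti}, and in Section~\ref{linear} to prove Theorem~\ref{weights}. Corollary~\ref{finite} is proved at the end of Section~\ref{linear}.

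\section{Background material}\label{BM}

We write $S^1=\R/\Z$. For $t$ in $\R$ or $S^1$, we denote by $\{t\}\in[0,1)$ its fractional part and by $\|t\|$ its distance to $\Z$. Cohomology has complex coefficients unless stated otherwise. \emph{All cohomological degrees are halved}, so that $H^{2j}$ has degree $j$. The weights at a fixed component are the weights of its normal bundle, repeated with multiplicity.

\subsection{Hamiltonian actions}
Our convention is $d\langle\psi,\xi\rangle=-\iota_{\xi^\#}\omega$. When $\cc_1=[\omega]$, the equivariant extensions of these two classes differ by a constant, which justifies \eqref{wsf}. We have $\dim H^*(\M)=\dim H^*(\M^T)$. For $T=S^1$, the ring $H^*_{S^1}(\M)$ is a free module over $H^*_{S^1}(pt)=\C[x]$, with a basis which restricts to a basis of $H^*(\M)$ \cite{Ki}. Restriction to the fixed set becomes an isomorphism after inverting $x$.

For a circle action, let $F_-$ and $F_+$ be the fixed components where $\psi$ is minimal and maximal. We write
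$$
\psi(\M)=[-m_-,m_+],\qquad m=m_-+m_+.
$$
By \eqref{wsf}, $m_\pm$ is the sum of the absolute values of the weights at $F_\pm$.

\begin{lemma}\label{divides}
Let $w$ be a weight of a monotone Hamiltonian $T$-space at $F$. Then $\psi(F')-\psi(F)$ is a nonzero integer multiple of $w$ for some fixed component $F'$.
\end{lemma}
\begin{proof}
Let $Z$ be the component of $\M^{\ker w}$ containing $F$. The action on $Z$ is nontrivial, so $Z$ contains a fixed component $F'$ with $\psi(F')\neq\psi(F)$. The isotropy representations of $\ker w$ at $F$ and $F'$ are isomorphic. Hence the sums of the weights agree modulo $w$.
\end{proof}

\begin{lemma}\label{visible}
Let $w$ be a weight of a circle action with isolated fixed points on a compact almost complex manifold $\M$. Then there is a fixed point at which $|w|$ is a weight and $-|w|$ is not.
\end{lemma}
\begin{proof}
Put $a=|w|$ and consider a component $Z$ of $\M^{\Z_a}$ in which $w$ occurs. The multiset of all weights of $Z$ is symmetric under a change of sign \cite{Ha}, so $a$ is its smallest positive element. By \cite[Proposition 2.2]{JT} applied to $Z$, for each $j$ the weight $-a$ occurs at points with $j+1$ negative weights as often as $a$ occurs at points with $j$ negative weights. Among the points of $Z$ where $a$ or $-a$ occurs, take one with the fewest negative weights in $Z$.
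\end{proof}

\subsection{Orbifold quantum cohomology}\label{oqc}
Let $\M$ be a monotone Hamiltonian $S^1$-space and let $\ell>m$ be a prime. Put
$$
G=\tfrac1\ell\Z/\Z\subset S^1,\qquad \zeta=\tfrac1\ell\in G.
$$
By Lemma~\ref{divides} no weight is divisible by $\ell$. Every component of $\M^G$ contains a fixed point of the circle, so $\M^G=\M^{S^1}$. If the weights at $F$ are $w_1,\dots,w_r$, the \textbf{age} of $g\in G$ at $F$ is
\begin{equation}\label{age}
a_F(g)=\sum_{k=1}^r\{w_kg\}\equiv-\psi(F)g \pmod\Z.
\end{equation}
For $g\neq0$ we have $a_F(g)+a_F(-g)=r$.

Since $G$ acts trivially on cohomology, the even part of the Chen--Ruan cohomology of $[\M/G]$ is
$$
R=\bigoplus_{g\in G}R_g,\qquad R_0=H^{\mathrm{ev}}(\M),\qquad R_g=\bigoplus_FH^{\mathrm{ev}}(F)\quad(g\neq0).
$$
The subspace $H^{2j}(F)\subset R_g$ has degree $j+a_F(g)$. For $g\neq0$, let $\one_F^g\in R_g$ be the class $1\in H^0(F)$. The Chen--Ruan product preserves degrees. We need the following instances of it, in which the obstruction bundle is zero \cite{CR1,CH}. Let $g,h\neq0$.
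\begin{itemize}
\item[(C1)] $R_0$ has the cup product, and it acts on $R_g$ by restriction.
\item[(C2)] $\one^g_F\cdot\one^h_{F'}=0$ if $F\neq F'$, and $\one_F^g\cdot\one_F^{-g}\in R_0$ is the class dual to $F$.
\item[(C3)] If $a_F(g)+a_F(h)=a_F(g+h)$, then $\one^g_F\cdot\one^h_F=\one_F^{g+h}$.
\end{itemize}

Chen and Ruan \cite{CR2} construct Gromov--Witten invariants of compact symplectic orbifolds. They show that the three-point invariants of genus zero define an associative deformation of this product \cite[Theorem 3.4.3]{CR2}; see also \cite{MSS} for global quotients. A curve class $\beta$ lowers the degree by $\cc_1(\beta)$. In our case this is the area of $\beta$, which is positive for nonconstant curves. Degrees lie in $[0,n]$, so by Gromov compactness finitely many classes contribute, and we can set all Novikov variables equal to $1$. We obtain a commutative associative unital product $*$ on $R$ with the following properties:
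\begin{itemize}
\item[(Q1)] $R_g*R_h\subset R_{g+h}$.
\item[(Q2)] For homogeneous $y$ and $z$, the difference $y*z-y\cdot z$ is a sum of terms of degree less than $\deg y+\deg z$.
\end{itemize}
For $y\neq0$, let $\nu(y)\geq 0$ be the largest degree of a nonzero homogeneous component of $y$, and put $\nu(0)=-\infty$. Then $\nu(y*z)\leq\nu(y)+\nu(z)$. On $R_0\setminus\{0\}$ the function $\nu$ takes integer values, and
\begin{equation}\label{scalar}
y\in R_0,\quad\nu(y)<1\quad\Longrightarrow\quad y\in\C\cdot1.
\end{equation}

\section{Invertible classes of small degree}\label{inv}

In this section $\M$ is a monotone Hamiltonian $S^1$-space of dimension $2n$.

\begin{prop}\label{seidel}
For all sufficiently large primes $\ell$, the product $\one_{F_-}^{\zeta}*\one_{F_+}^{-\zeta}$ is a nonzero multiple of $1$.
\end{prop}
\begin{proof}
The degrees of the two factors add up to $m/\ell<1$, so the product is a multiple of $1$. The coefficient is the Gromov--Witten count of orbifold stable maps of genus zero and area $m/\ell$ with three marked points. The first two lie in the sectors $(F_-,\zeta)$ and $(F_+,-\zeta)$, and the third is sent to a given point.

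Fix an invariant compatible almost complex structure $\J$. Fix a point $q\in\M$ whose gradient line $\gamma$, with $\gamma(0)=q$, runs from $F_-$ to $F_+$; such points form an open dense set. The map $u_0(s,t)=t\cdot\gamma(s)$ on $\R\times S^1$ extends to a $\J$-holomorphic sphere of area $m$. Its quotient by $G$ is a stable map of the above type through the image of $q$. We show that, for large $\ell$, it is the only one and it is cut out transversally. The count is then nonzero.

\emph{Step 1: the domain is a chain.} Such a stable map is the quotient of a $G$-equivariant stable map to $\M$ of area $m$. In its domain, consider the chain of components joining the first two marked points. The $G$-cover is trivial over each tree attached to this chain. A nonconstant component in such a tree would give $\ell$ spheres in $\M$, each of positive integer area, which is impossible as $\ell>m$. By stability there are no such trees. Hence the cover is a chain of $\J$-holomorphic spheres $u$ which satisfy $u(s,t+\zeta)=\zeta\cdot u(s,t)$ in cylindrical coordinates. Their poles are mapped to $\M^G=\M^{S^1}$.

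\emph{Step 2: each sphere is $S^1$-equivariant.} This is the usual argument for Floer trajectories of a small autonomous Hamiltonian (cf.\ \cite{SZ}). The map $v(s,t)=(-t/\ell)\cdot u(s/\ell,t/\ell)$ is $1$-periodic in $t$, and
$$
\partial_sv+\J\partial_tv=\ell^{-1}\grad\psi,\qquad\int_{\R\times S^1}|\partial_sv|^2\leq m/\ell.
$$
By the mean value inequality and elliptic estimates \cite[Chapter 4]{MS}, we have $|dv|+|\nabla dv|\leq\epsilon$, where $\epsilon\geq1/\ell$ does not depend on $u$ and tends to $0$ as $\ell\to\infty$. Here $\nabla$ is a Hermitian connection.

Let $\eta=\partial_tv$. Differentiating the equation gives $\nabla_s\eta+\J\nabla_t\eta=B\eta$, with $|B|+|\nabla B|=O(\epsilon)$. Applying $\nabla_s-\J\nabla_t$, we get
$$
\nabla_s^2\eta+\nabla_t^2\eta=O(\epsilon)\,(|\eta|+|\nabla\eta|).
$$
Therefore $E(s)=\int_{S^1}|\eta|^2dt$ satisfies $E''\geq\int_{S^1}|\nabla\eta|^2dt-O(\epsilon)E$. Each loop $v(s,\cdot)$ lies in a small coordinate ball, in which $\eta$ has mean zero and $\nabla_t\eta=\partial_t\eta+O(\epsilon)|\eta|$. The Poincar\'e inequality gives $E\leq\kappa\int_{S^1}|\nabla_t\eta|^2dt$, with $\kappa$ independent of $u$ and $\ell$. So $E$ is convex when $\ell$ is large. It tends to $0$ at both ends, hence it vanishes.

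Thus every sphere in the chain is swept out by a gradient line. The one through $q$ is $u_0$, which takes up all the area. By stability there is no other component.

\emph{Step 3: transversality.} A sphere with three marked points has no moduli. So the linearized problem is the restriction of the linearized Cauchy--Riemann operator $D_{u_0}$ to $G$-invariant sections. By the dimension formula \cite[Theorem 2.3.8]{CR2}, its real index is $2(n+m/\ell-m_-/\ell-m_+/\ell)=2n$.

The kernel of $D_{u_0}$ is a finite dimensional representation of $S^1$ which does not depend on $\ell$. For large $\ell$, its $G$-invariant elements are therefore $S^1$-invariant. These solve a first order linear differential equation along $\gamma$, so they are determined by their value in $T_q\M$. Hence the restricted operator has a kernel of dimension at most $2n$. It follows that it is surjective, and that evaluation at the third marked point maps its kernel isomorphically onto $T_q\M$.
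\end{proof}

From now on $\ell$ is large enough for Proposition~\ref{seidel} to hold. Then each $R_g$ contains invertible elements.

\begin{defin}
For $g\in G$, let $\rho(g)$ be the minimum of $\nu(U)$ over all invertible $U\in R_g$.
\end{defin}

We have $\rho(0)=0$ and $\rho(g+h)\leq\rho(g)+\rho(h)$. By Proposition~\ref{seidel},
\begin{equation}\label{rho}
\rho(j\zeta)\leq m_-j/\ell,\qquad\rho(-j\zeta)\leq m_+j/\ell\qquad\text{for all integers }j\geq0.
\end{equation}

\begin{lemma}\label{unique}
Let $y\in R_g$ be nonzero, with $\nu(y)+\rho(-g)<1$. Then $y$ is invertible and $\nu(y)=\rho(g)$.
\end{lemma}
\begin{proof}
Let $U\in R_g$ and $V\in R_{-g}$ be invertible elements realizing $\rho(g)$ and $\rho(-g)$. By \eqref{scalar}, $y*V$ is a nonzero scalar. So $y$ is invertible and $\nu(U)\leq\nu(y)$. Then $U*V$ is also a scalar, and $y$ is a multiple of $U$.
\end{proof}

\begin{lemma}\label{near}
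If $\rho(g)+\rho(-g)<1$, then $\|\psi(F)g\|\leq\rho(g)+\rho(-g)$ for every fixed component $F$.
\end{lemma}
\begin{proof}
We may assume that $g\neq0$. With $U$ and $V$ as above, $U*V$ is a nonzero scalar. So the integer $i=\nu(V*\one_F^g)$ satisfies both $i\leq a_F(g)+\rho(-g)$ and $a_F(g)\leq i+\rho(g)$. Now use \eqref{age}.
\end{proof}

\section{The image of the moment map}\label{image}

The previous section imposes the following restriction on the weights at the maximum.

\begin{prop}\label{ineq}
Let $\M$ be a monotone Hamiltonian $S^1$-space, and let $-w_1,\dots,-w_r$ be the weights at $F_+$. Then
$$
\sum_{k=1}^r\{w_k\theta\}+m_-\theta\geq1\qquad\text{for every real }\theta\geq1/m.
$$
\end{prop}
\begin{proof}
The left hand side is continuous from the right. So if the claim fails, it is less than $1-\epsilon$, for some $\epsilon>0$, on an open interval $I\subset(1/m,1)$. For large $\ell$ there are integers $0<i<j<\ell$ with $j/\ell\in I$ and $1-\epsilon<mi/\ell<1$. By \eqref{rho}, Lemma~\ref{unique} applies to $\one_{F_+}^{-i\zeta}$ and to $\one_{F_+}^{-j\zeta}$. It gives
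$$
\rho(-i\zeta)=m_+i/\ell,\qquad\rho(-j\zeta)=\sum_k\{w_kj/\ell\}.
$$
On the other hand $\rho(-i\zeta)\leq\rho(-j\zeta)+m_-(j-i)/\ell$. Hence
$$
mi/\ell\leq\sum_k\{w_kj/\ell\}+m_-j/\ell<1-\epsilon,
$$
which is a contradiction.
\end{proof}

We combine this with a one-sided version of Dirichlet's theorem, of the kind used in \cite{He,LZ}.

\begin{lemma}\label{dirichlet}
Given real numbers $w_1\geq\dots\geq w_r>0$, there is a real $\theta$ with $1\leq w_1\theta\leq K_r/(2r)$ and $\sum_k\{w_k\theta\}\leq\frac12$.
\end{lemma}
\begin{proof}
Put $\beta_k=w_k/w_1$ and $Q_k=\lceil4r/\beta_k\rceil\geq4r$ for $k\leq r$, and put $\beta_{r+1}=0$. Let $j$ be the least index with $\beta_{j+1}\leq1/(4rQ_j^{j-1})$. For $i<j$ we have $Q_{i+1}\leq16r^2Q_i^{i-1}\leq Q_i^{i+1}$. Since $Q_1=4r$, this gives $Q_j\leq(4r)^{j!}$.

As $\beta_1=1$, Dirichlet's theorem gives an integer $1\leq q\leq Q_j^{j-1}$ with $\|q\beta_k\|\leq1/Q_j\leq\beta_k/(4r)$ for all $k\leq j$. Let $t=q+1/(4r)$. Then $\{t\beta_k\}\leq1/(2r)$ for $k\leq j$. For $k>j$ we have $t\beta_k\leq2Q_j^{j-1}\beta_{j+1}\leq1/(2r)$. Finally $t\leq2Q_j^{j-1}\leq Q_j^j/(2r)\leq K_r/(2r)$. So we can take $\theta=t/w_1$.
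\end{proof}

\begin{proof}[Proof of Theorem~\ref{polytope}]
(i) First let $T=S^1$. Apply Lemma~\ref{dirichlet} to the absolute values $w_1\geq\dots\geq w_r$ of the weights at $F_+$. Since $\theta\geq1/w_1\geq1/m$, Proposition~\ref{ineq} gives $m_-\theta\geq\frac12$. Hence
$$
m_+\leq rw_1\leq K_r/(2\theta)\leq K_nm_-.
$$
For a general torus, apply this to all its subcircles, with both orientations. We find that the support function of $-\Delta$ is at most that of $K_n\Delta$ in every rational direction, which proves (i).

(ii) Now $w_1,\dots,w_r$ are the weights at $F_-$. We have $m\leq W$, so the bound on the weights follows from Lemma~\ref{divides}. Let $\sigma=\lfloor\ell/(12m)\rfloor/\ell$, which we also regard as an element of $G$. Consider the set
$$
B=\{g\in G\mid\|w_kg\|<w_k\sigma\ \text{ for }k=1,\dots,r\}.
$$
By averaging, some translate of the box $\prod_k[0,w_k\sigma)$ in $(S^1)^r$ contains $(w_1g,\dots,w_rg)$ for at least $\ell\prod_k(w_k\sigma)$ elements $g$. Their differences lie in $B$, so $|B|\geq\ell\prod_k(w_k\sigma)$.

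Let $g\in B$. The numbers $\{w_k(\sigma+g)\}$ and $\{w_k(\sigma-g)\}$ are positive, with sum $2w_k\sigma<1$. By (C3) and (Q2), the product $\one_{F_-}^{\sigma+g}*\one_{F_-}^{\sigma-g}$ is nonzero and has $\nu=2m_-\sigma$. It is invertible by \eqref{rho} and Lemma~\ref{unique}, and so are its two factors. Therefore
$$
\rho(g)+\rho(-g)\leq\rho(\sigma+g)+\rho(\sigma-g)+2\rho(-\sigma)\leq2m\sigma\leq\tfrac16.
$$
By Lemma~\ref{near}, $\cos(2\pi cg)\geq\frac12$ for every critical value $c$.

Let $L$ be the number of critical values. They are integers which are distinct modulo $\ell$. Parseval's identity gives
$$
\ell L=\sum_{g\in G}\Big|\sum_c\exp(2\pi icg)\Big|^2\geq|B|\,\frac{L^2}4.
$$
So $L\leq4/\prod_k(w_k\sigma)$, and we conclude by letting $\ell\to\infty$.
\end{proof}

\section{Defining the branches}\label{branches}

The bound on $L$ that we have just proved deteriorates when the weights at the minimum have very different sizes. To remove this dependence we pass to an equivariant version of $R$. In this section $\M$ is a monotone Hamiltonian $S^1$-space of dimension $2n$ and multiplicity at most $\mu$, and $e=\mu!$.

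\subsection{The equivariant ring}
We construct it from the non-equivariant theory. Fix an integer $k\geq\max\{3n,m\}$. Let $\M_k$ be the symplectic reduction of $\C^{k+1}\times\M$ by the diagonal circle at the zero level of $\pi|z|^2-(k+1)+\psi$. This moment map satisfies \eqref{wsf}, so $\M_k$ is monotone. As a manifold, $\M_k=S^{2k+1}\times_{S^1}\M$.

The action on the second factor makes $\M_k$ a monotone Hamiltonian $S^1$-space. Its fixed components are the products $\C P^k\times F$, with the same weights as $F$. In degrees at most $k$, the cohomology of $\M_k$ is $H^*_{S^1}(\M)$, and that of $\C P^k\times F$ is $H^*(F)[x]$. We take $\ell$ large enough for Proposition~\ref{seidel} to hold for $\M_k$.

Consider the free $\C[x]$-module
$$
\A=\bigoplus_{g\in G}\A_g,\qquad\A_0=H_{S^1}^{\mathrm{ev}}(\M),\qquad\A_g=\bigoplus_FH^{\mathrm{ev}}(F)[x]\quad(g\neq0).
$$
We define degrees and $\nu$ as before, with $\deg x=1$. Choose a homogeneous basis $\{b_i\}$ of $\A$, made of bases of the $\A_g$, which contains $1$ and all the $\one_F^g$. Its elements have degree at most $n$.

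Define $\pi\colon\A\to R(\M_k)$ by $\pi(x^jb_i)=x^{*j}*b_i$. By (C1) and (Q2), $\pi$ restricts to a $\nu$-preserving bijection between the subspaces $\{\nu\leq k\}$. Let $b_ib_j\in\A$ be the element that corresponds to $b_i*b_j$ under this bijection, and extend $\C[x]$-bilinearly. Then $\pi$ is multiplicative and $\nu(yz)\leq\nu(y)+\nu(z)$. Products of three basis elements have $\nu\leq3n\leq k$, where $\pi$ is injective. So $\A$ is a commutative, associative, $G$-graded $\C[x]$-algebra. By Section~\ref{oqc} and Proposition~\ref{seidel} it has the following properties:
\begin{itemize}
\item[(A1)] The graded ring associated to $\A_0$ is $H^{\mathrm{ev}}_{S^1}(\M)$, with the cup product.
\item[(A2)] The component of $\one^g_{F'}\one_F^{-g}$ of degree $a_{F'}(g)+a_F(-g)$ is zero if $F'\neq F$. If $F'=F$, it is the equivariant class dual to $F$.
\item[(A3)] The element $U=\one_{F_-}^\zeta$ is invertible.
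\end{itemize}

\subsection{The branches at infinity}
Let $\Sigma=\Spec\A_0$. This is an affine curve, possibly reducible and nonreduced, which is finite and flat over the $x$-line. Let $\mathbb K$ be the field of Puiseux series in $x^{-1}$, and let $\deg\colon\mathbb K\to\Q\cup\{-\infty\}$ be the leading exponent of $x$.

\begin{defin}
A \textbf{branch} is a homomorphism of $\C[x]$-algebras $\phi\colon\A_0\to\mathbb K$. For $f\in\A_g$ we have $f^\ell\in\A_0$, and we put
$$
h_\phi(f)=\tfrac1\ell\deg\phi(f^\ell).
$$
By the zeros of $f$ we mean the zeros of $f^\ell$ on $\Sigma$.
\end{defin}

Note that $h_\phi(ff')=h_\phi(f)+h_\phi(f')$, and that $h_\phi=\deg\circ\,\phi$ on $\A_0$. Multiplying by a power of $U$, we see that $h_\phi(f+f')\leq\max\{h_\phi(f),h_\phi(f')\}$ for $f,f'\in\A_g$.

Each branch lies on a unique irreducible component $Z$ of $\Sigma$, and the branches on $Z$ are the $\C(x)$-embeddings of its function field in $\mathbb K$. For $\phi$ on $Z$, we have $h_\phi(f)=-\infty$ exactly when $f$ vanishes identically on $Z$.

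Each branch also determines a fixed component. Let $\B\subset\A_0\otimes_{\C[x]}\C((x^{-1}))$ be the $\C[[x^{-1}]]$-span of the elements $x^{-\nu(b_i)}b_i$, for $b_i\in\A_0$. It is a subalgebra. For $y\in\A_0$ and $i\in\Z$, we have $x^{-i}y\in\B$ if and only if $\nu(y)\leq i$. By (A1) and localization,
$$
\B/x^{-1}\B\cong H^{\mathrm{ev}}_{S^1}(\M)/(x-1)\cong\prod_FH^{\mathrm{ev}}(F).
$$
By Hensel's lemma $\B=\prod_F\B_F$, where $\B_F$ is a local ring, free of rank $\dim H^{\mathrm{ev}}(F)$ over $\C[[x^{-1}]]$. A branch $\phi$ extends to $\B$ and factors through a unique $\B_F$. We then say that $\phi$ is a branch \textbf{at} $F$, and we write $\psi_\phi=\psi(F)$. Since $\B_F$ is local and integral over $\C[[x^{-1}]]$, every $z\in\B$ satisfies
\begin{equation}\label{unit}
\deg\phi(z)\leq0,\quad\text{with equality if and only if $z$ is a unit in }\B_F.
\end{equation}
The number of branches at $F$ is between $1$ and $\dim H^{\mathrm{ev}}(F)$. In particular, at most $\mu$ branches share the same value of $\psi_\phi$.

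\begin{lemma}\label{h}
Let $\phi$ be a branch at $F$ and let $f\in\A_g$.
\begin{itemize}
\item[(1)] $h_\phi(f)\leq\nu(f)$.
\item[(2)] If $g\neq0$, then $h_\phi(\one_F^g)=a_F(g)$, and $h_\phi(\one^g_{F'})<a_{F'}(g)$ for $F'\neq F$.
\item[(3)] If $h_\phi(f)$ is finite, then $h_\phi(f)\equiv-\psi_\phi\,g$ modulo $\frac1e\Z$. If $F$ is a point, this holds modulo $\Z$.
\item[(4)] If $f$ does not vanish identically on an irreducible component $Z$, the sum of $h_{\phi'}(f)$ over the branches $\phi'$ on $Z$ is a non-negative integer. If this sum is $0$, then $f$ has no zeros on $Z$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Apply \eqref{unit} to $x^{-\nu(f^\ell)}f^\ell$.

(2) Let $2r$ be the codimension of $F$. The equivariant Euler class of the normal bundle of $F$ is invertible at $x=1$. So by (A2), $x^{-r}\one_F^g\one_F^{-g}$ is a unit in $\B_F$. Hence $h_\phi(\one_F^g)+h_\phi(\one_F^{-g})=r=a_F(g)+a_F(-g)$, and the equality follows from (1). For $F'\neq F$, (A2) gives $\nu(\one_{F'}^g\one_F^{-g})<a_{F'}(g)+a_F(-g)$, and we use (1) again.

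(3) The image of $\phi$ lies in an extension of $\C((x^{-1}))$ of degree at most $\dim H^{\mathrm{ev}}(F)\leq\mu$. This proves the claim for $g=0$. For $g\neq0$, apply this case to $f\one_F^{-g}$ and use (2) and \eqref{age}.

(4) For $y\in\A_0$, the product of the $\phi'(y)$ is the norm of $y|_Z$. It is a polynomial in $x$, and if it is a nonzero constant then $y|_Z$ is a unit. This proves the claim for $g=0$. Applied to $U^{\ell}$ and $U^{-\ell}$, it shows that the sum is $0$ for $U$. In general write $f=U^jy$ with $y\in\A_0$.
\end{proof}

\section{The number of fixed components}\label{count}

\subsection{Limits of circles}
For $w\in\Z^r$, we map $G$ to $(S^1)^r$ by $g\mapsto wg$.

\begin{lemma}\label{limit}
Let $w^{(i)}$ be a sequence of nonzero vectors in $\Z^r$. After passing to a subsequence, there is a subtorus $\TT\subset(S^1)^r$ such that:
\begin{itemize}
\item[(1)] the Lie algebra of $\TT$ contains every $w^{(i)}$;
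\item[(2)] if $u\in\Z^r$ is a character which is nontrivial on $\TT$, then $u\cdot w^{(i)}\neq0$ for all large $i$;
\item[(3)] for any primes $\ell_i>i\,|w^{(i)}|$, the images of the groups $G_i=\frac1{\ell_i}\Z/\Z$ under $g\mapsto w^{(i)}g$ become equidistributed in $\TT$.
\end{itemize}
\end{lemma}
\begin{proof}
By a diagonal argument we may assume that, for each $u\in\Z^r$, the number $u\cdot w^{(i)}$ is either zero for all large $i$ or nonzero for all large $i$. The vectors $u$ of the first kind form a saturated subgroup, which is the annihilator of a subtorus $\TT$. This subgroup is finitely generated, so (1) and (2) hold after discarding finitely many terms. If $u$ is nontrivial on $\TT$, then $0<|u\cdot w^{(i)}|<\ell_i$ for large $i$. The average of this character over $G_i$ is then zero, and (3) follows from Weyl's criterion.
\end{proof}

In the next lemma, the size of the summands is allowed to depend on the proportion $c$ that we obtain. This will be essential.

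\begin{lemma}\label{sums}
Fix $r\geq1$, a number $0<\delta<1$ and a function $\varepsilon\colon(0,1]\to\R_{>0}$. There is $c_0>0$ with the following property. Given $w\in\Z_{>0}^r$, put $a(g)=\sum_k\{w_kg\}$. Then there is $c\in[c_0,1]$ such that, for all large primes $\ell$, at least $c\ell$ elements of $G$ can be written as $g_1+\dots+g_j$ with
$$
0<a(g_h)\leq\varepsilon(c)\ \text{ for all }h,\qquad a(g_1)+\dots+a(g_j)\leq\delta.
$$
\end{lemma}
\begin{proof}
Otherwise there are vectors $w^{(i)}$ for which no $c\geq1/i$ works. Apply Lemma~\ref{limit}, and give the Lie algebra $\mathfrak t\subset\R^r$ of $\TT$ the norm $|v|_1=\sum|v_k|$. It contains vectors with positive coordinates. So there is an open ball $\Omega\subset\mathfrak t$ whose closure consists of vectors with positive coordinates and norm at most $\delta$. It embeds in $\TT$; let $2c$ be its Haar measure.

Choose an integer $j\geq2\delta/\varepsilon(c)$. Then choose $\kappa>0$ so small that every vector within distance $2\kappa$ of $\frac1j\Omega$ has positive coordinates and norm at most $\min\{\varepsilon(c),\delta\}$. Let $\Lambda\subset\mathfrak t$ be the preimage of the image of $G$ under the exponential map. By Lemma~\ref{limit}(3), for large $i$ and all primes $\ell>i\,|w^{(i)}|$, the lattice $\Lambda$ is $\kappa$-dense and $|\Lambda\cap\Omega|\geq c\ell$.

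Given $v\in\Lambda\cap\Omega$, choose $v_h\in\Lambda$ within distance $\kappa$ of $hv/j$ for $0\leq h\leq j$, with $v_0=0$ and $v_j=v$. The vector $v_h-v_{h-1}$ has coordinates in $(0,1)$. So it comes from an element $g_h\in G$ with $a(g_h)=|v_h-v_{h-1}|_1\leq\varepsilon(c)$, and $\sum_ha(g_h)=|v|_1\leq\delta$. Thus $c$ works for all large $i$, which is a contradiction.
\end{proof}

\subsection{Counting the branches}
We abbreviate $a(g)=a_{F_-}(g)$ and $f_g=\one_{F_-}^g\in\A_g$.

\begin{prop}\label{key}
There are constants $D,\varepsilon_0>0$, depending only on $n$ and $\mu$, with the following property. Let $\M$ be as in Section~\ref{branches} and let $\ell$ be sufficiently large. Then there are at most $D$ branches, and
$$
h_\phi(f_g)\geq-D\,a(g)
$$
for every branch $\phi$ and every $g\in G$ with $0<a(g)\leq\varepsilon_0$.
\end{prop}
\begin{proof}
Put $\delta=1/(8\pi e)$ and $\varepsilon(c)=c/(8e\mu)$, where as before $e=\mu!$. Let $c_0$ be the smallest of the constants given by Lemma~\ref{sums} for $r\leq n$. Put $D=4\mu/c_0$ and $\varepsilon_0=\varepsilon(c_0)$. Let $c\geq c_0$ be the number which the lemma assigns to the weights at $F_-$, and write $\varepsilon=\varepsilon(c)\geq\varepsilon_0$. We call $g$ \emph{small} if $0<a(g)\leq\varepsilon$.

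Let $Y\subset\Sigma$ be the union of the irreducible components on which no $f_g$, with $g$ small, vanishes identically. By Lemma~\ref{h}(2), all branches at $F_-$ lie on $Y$. Let $d\geq1$ be the number of branches on $Y$. In Steps 1 and 2 all sums over $\phi$ run over these branches.

\emph{Step 1: $d\leq4\mu/c$.} Let $g=g_1+\dots+g_j$ be as in Lemma~\ref{sums}, and put $f=f_{g_1}\cdots f_{g_j}\in\A_g$. This element does not vanish identically on any component of $Y$. By Lemma~\ref{h}(1) and (4), we have $h_\phi(f)\leq\delta$ and $\sum_\phi h_\phi(f)\geq0$. Therefore $\sum_\phi|h_\phi(f)|\leq2\delta d$. By Lemma~\ref{h}(3),
$$
\sum_\phi\cos(2\pi e\psi_\phi g)=\sum_\phi\cos\big(2\pi e\,h_\phi(f)\big)\geq d-4\pi e\delta d=\frac d2.
$$
This holds for at least $c\ell$ elements $g$. For $\ell>\max\{m,\mu\}$, Parseval's identity gives
$$
c\ell\,\frac{d^2}4\leq\sum_{g\in G}\Big|\sum_\phi\exp(2\pi ie\psi_\phi g)\Big|^2=\ell\cdot\#\{(\phi,\phi')\mid\psi_\phi=\psi_{\phi'}\}\leq\ell\mu d.
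$$
So $d\leq4\mu/c\leq D$, and $d\varepsilon\leq1/(2e)$.

\emph{Step 2: $Y$ is open and closed.} Let $g$ be small. Then $\sum_\phi h_\phi(f_g)\leq d\varepsilon<1$. By Lemma~\ref{h}(4) this sum is $0$, and $f_g$ has no zeros on $Y$. Each term is at most $a(g)$, so
\begin{equation}\label{lower}
h_\phi(f_g)\geq-(d-1)\,a(g)\qquad\text{for every branch $\phi$ on }Y.
\end{equation}
Since none of these $f_g$ has a zero on $Y$, every irreducible component which meets $Y$ is contained in $Y$.

\emph{Step 3: if one branch at $F$ lies on $Y$, then all of them do.} Let $\phi$ be a branch at $F$ which lies on $Y$, and let $g$ be small. Put $z=f_g\one_F^{-g}\in\A_0$ and $i=\nu(z)\in\Z$, so that $i\leq\varepsilon+a_F(-g)$. By \eqref{lower} and Lemma~\ref{h}(1) and (2),
$$
i\geq h_\phi(z)\geq a_F(-g)-(d-1)\varepsilon\geq i-d\varepsilon>i-\tfrac1e.
$$
But $h_\phi(z)\in\frac1e\Z$, so $h_\phi(z)=i$. By \eqref{unit}, $x^{-i}z$ is a unit in $\B_F$. Hence $h_{\phi'}(f_g)$ is finite for every branch $\phi'$ at $F$.

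\emph{Step 4: $Y=\Sigma$.} By Step 2 there is an idempotent $y\in\A_0$ which is $1$ on $Y$ and $0$ on its complement. By Step 3, its image in each of the Artinian rings $\B_F[x]$ is $0$ or $1$. Thus $y\in\B$, that is, $\nu(y)\leq0$. So $y$ is a scalar, and $y=1$.

The proposition now follows from Step 1 and \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{betti}]
A generic subcircle of $T$ has the same fixed set and the same multiplicity as $T$, so we may assume that $T=S^1$. There is at least one branch at each fixed component. By Proposition~\ref{key} there are at most $D$ components, and so $\dim H^*(\M)=\dim H^*(\M^{S^1})\leq\mu D$.
\end{proof}

\section{Linear relations among the weights}\label{linear}

When the fixed points are isolated, there is exactly one branch at each fixed point $P$. We write $h_P$ for the corresponding function.

\begin{proof}[Proof of Theorem~\ref{weights}]
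Suppose first that $T=S^1$. Reversing the action if necessary, we may assume that the given fixed point is the minimum. If the theorem fails, there is a sequence of spaces $\M_i$ such that some weight of $\M_i$ is not a combination of the weights at the minimum with integer coefficients of absolute value at most $i$.

By Theorem~\ref{betti} we may assume that all the $\M_i$ have the same number $N$ of fixed points. We label these points by one set, with $P_0$ standing for the minimum, and we order the weights at each of them. This gives vectors $w^{(i)}=(w^{(i)}_{Pk})\in\Z^{nN}$.

Let $\TT$ be given by Lemma~\ref{limit}, and let $\chi_{Pk}\colon\TT\to S^1$ be the coordinate characters, which are all nontrivial. Choose primes $\ell_i$ large enough for Lemma~\ref{limit}(3) and Proposition~\ref{key}, and regard $G_i$ as a subgroup of $\TT$. The ages for $\M_i$ are then the restrictions to $G_i$ of the functions
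$$
a_P(t)=\sum_{k=1}^n\{\chi_{Pk}(t)\},\qquad t\in\TT.
$$

Let $\kappa\in\TT$ satisfy $\chi_{P_0k}(\kappa)=0$ for all $k$. We will prove that $\chi_{Pk}(\kappa)=0$ for all $P$ and $k$. By Pontryagin duality, each $\chi_{Pk}$ is then an integer combination of $\chi_{P_01},\dots,\chi_{P_0n}$. By Lemma~\ref{limit}(1) the weights of every $\M_i$ satisfy these same relations, which contradicts the choice of the $\M_i$.

\emph{Step 1: $a_P(t+\kappa)=a_P(t)$ for almost all $t\in\TT$.} Fix $P$, and put $\sigma_Q=\sum_k(\chi_{Qk}-\chi_{Pk})$ for $Q\neq P$. Write $t'=t+\kappa$. For almost all $t$, no coordinate character vanishes at $t$ or $t'$, and each $\sigma_Q$ is either trivial on $\TT$ or nonzero at $t'$. Fix such a $t$.

For small $s>0$, the values of the $\chi_{P_0k}$ at $\kappa+sw^{(1)}$ are small and positive. The groups $G_i$ become dense in $\TT$. So, letting $s\to0$ slowly, we find $g_i\in G_i$ with $g_i\to\kappa$ and $0<a_{P_0}(g_i)\to0$. Choose also $t_i\in G_i$ with $t_i\to t$, and put $t_i'=t_i+g_i$.

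We work in the ring $\A$ of $\M_i$, for large $i$. Let $Q\neq P$. By Lemma~\ref{h}(2) and (3), the difference $a_Q(t_i')-h_P(\one_Q^{t_i'})$ is positive. If it is finite, it is congruent to $\sigma_Q(t_i')$ modulo $\Z$. By the choice of $t$, there is $\gamma>0$, independent of $i$, such that
\begin{equation}\label{gap}
h_P(\one_Q^{t_i'})\leq a_Q(t_i')-\gamma\qquad\text{for all }Q\neq P.
\end{equation}
Now expand
$$
y=f_{g_i}\one_P^{t_i}=\sum_Qc_Q(x)\,\one_Q^{t_i'},\qquad c_Q\in\C[x].
$$
We have $\nu(y)\leq a_P(t_i)+a_{P_0}(g_i)$. By Proposition~\ref{key}, $h_P(y)\geq a_P(t_i)-Da_{P_0}(g_i)$. If $c_P$ were zero, \eqref{gap} would give $h_P(y)\leq\nu(y)-\gamma$, which is impossible for large $i$. So $c_P\neq0$, and
$$
a_P(t_i')\leq\nu(y)\leq a_P(t_i)+a_{P_0}(g_i).
$$
In the limit, $a_P(t+\kappa)\leq a_P(t)$. Both sides have the same integral over $\TT$, so they are equal almost everywhere.

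\emph{Step 2: recovering the weights.} For a nontrivial character $\chi$ of $\TT$, let
$$
n_P(\chi)=\#\{k\mid\chi_{Pk}=\chi\}-\#\{k\mid\chi_{Pk}=-\chi\}.
$$
From the Fourier series of $\{\cdot\}$, the Fourier coefficient of $a_P$ at $\chi$ is a nonzero constant times
\begin{equation}\label{fourier}
\sum_j\frac{n_P(\chi/j)}j,
\end{equation}
where $j$ runs over the positive integers which divide $\chi$ in the character lattice. By Step 1 this sum vanishes whenever $\chi(\kappa)\neq0$. In that case $(\chi/j)(\kappa)\neq0$ as well. So, by induction on the divisibility of $\chi$, we get $n_P(\chi)=0$ for all $P$ and all $\chi$ with $\chi(\kappa)\neq0$.

By Lemma~\ref{limit}, for large $i$ two weights of $\M_i$ are equal (resp.\ opposite) if and only if the corresponding characters are. Lemma~\ref{visible} then shows that for each $\chi_{Pk}$ there is a point $Q$ with $n_Q(\chi_{Pk})\neq0$. Hence $\chi_{Pk}(\kappa)=0$. This proves the theorem for circles.

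For a general torus, consider the finite set of characters $w-\sum_jk_jw_j$, where $w$ is a weight and $|k_j|\leq C'(n,\mu)$. Choose a generic subcircle which has its minimum at the given fixed point, and on which no nonzero element of this set vanishes. The relations that hold for this circle then hold for $T$.
\end{proof}

\begin{exm}
Monotonicity cannot be dropped. Toric blow-ups of $\C P^2$ have arbitrarily many fixed points, and the moment map is injective on them. Moreover, for each $k\geq0$, the $k$-th Hirzebruch surface has a Hamiltonian circle action with weights
$$
\{1,1\},\quad\{-1,1\},\quad\{-1,k+1\},\quad\{-1,-k-1\}.
$$
So without monotonicity the weights at the minimum do not control the others, even when there are four fixed points.
\end{exm}

\begin{rmk}
For non-isolated fixed points, the dependence on $\mu$ in Theorem~\ref{betti} is necessary. The twistor spaces $X$ of compact hyperbolic $6$-manifolds are monotone and have unbounded Euler characteristic \cite{FP}, and the circle acts on $X\times S^2$ by rotating the second factor. Theorem~\ref{polytope} and Corollary~\ref{finite}(i) do apply to such unbounded families.
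\end{rmk}

We can now prove the corollary stated in the Introduction.

\begin{proof}[Proof of Corollary~\ref{finite}]
(i) Let $d=\dim T\leq n$, and let $F$ be the fixed component over a vertex of $\Delta$. The action is effective, so the weights $w_1,\dots,w_r\in\Z^d$ at $F$ span $\R^d$. By the linear model of the action near $F$, the absolute value of each nonzero $d\times d$ minor of the matrix $(w_1,\dots,w_r)$ is the order of a finite stabilizer. So it is at most $s$. Put one nonsingular submatrix in Hermite normal form and apply Cramer's rule. This leaves finitely many possibilities for $(w_1,\dots,w_r)$ up to $GL(d,\Z)$.

For each of them, fix a primitive lattice vector $\xi$ which pairs positively with all the $w_k$. The polytope $\Delta$ lies in the cone with apex $-\sum_kw_k$ spanned by the $w_k$. By Theorem~\ref{polytope}(i), it also lies in the half-space $\langle\cdot,\xi\rangle\leq K_n\sum_k\langle w_k,\xi\rangle$. The intersection of these two sets is bounded. The vertices of $\Delta$ are lattice points by \eqref{wsf}, and the weights are bounded by Lemma~\ref{divides}. This proves (i).

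(ii) By Theorem~\ref{betti} the number of fixed points is bounded. By the localization formula, each Chern number is the sum over the fixed points of a fixed homogeneous polynomial of degree $n$ in the weights, divided by their product. It is therefore bounded in case a), by (i), and in case b). Chern numbers determine the complex cobordism class, so these two cases follow. In case c) we apply \cite[Theorem A]{KSZ}, which states that the monotone Hamiltonian GKM$_3$ spaces of given dimension and Euler characteristic lie in finitely many complex cobordism classes.
\end{proof}

\begin{thebibliography}{KMM}

\bibitem[CSS]{CSS} I. Charton, S. Sabatini and D. Sepe, \emph{Compact monotone tall complexity one $T$-spaces}, arXiv:2307.04198.

\bibitem[CH]{CH} B. Chen and S. Hu, \emph{A deRham model for Chen--Ruan cohomology ring of abelian orbifolds}, Math. Ann. \textbf{336} (2006).

\bibitem[CR1]{CR1} W. Chen and Y. Ruan, \emph{A new cohomology theory of orbifold}, Comm. Math. Phys. \textbf{248} (2004).

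\bibitem[CR2]{CR2} W. Chen and Y. Ruan, \emph{Orbifold Gromov--Witten theory}, in: Orbifolds in mathematics and physics, Contemp. Math. \textbf{310} (2002); arXiv:math/0103156.

\bibitem[CGG]{CGG} E. \c{C}ineli, V. Ginzburg and B. G\"urel, \emph{Pseudo-rotations and holomorphic curves}, Selecta Math. \textbf{26} (2020).

\bibitem[FP]{FP} J. Fine and D. Panov, \emph{Hyperbolic geometry and non-K\"ahler manifolds with trivial canonical bundle}, Geom. Topol. \textbf{14} (2010).

\bibitem[GG]{GG} V. Ginzburg and B. G\"urel, \emph{Hamiltonian pseudo-rotations of projective spaces}, Invent. Math. \textbf{214} (2018).

\bibitem[GLS]{GLS} L. Godinho, N. Lindsay and S. Sabatini, \emph{On a symplectic generalization of a Hirzebruch problem}, arXiv:2403.00949.

\bibitem[GS]{GS} L. Godinho and S. Sabatini, \emph{New tools for classifying Hamiltonian circle actions with isolated fixed points}, Found. Comput. Math. \textbf{14} (2014); arXiv:1206.3195.

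\bibitem[Ha]{Ha} A. Hattori, \emph{$S^1$-actions on unitary manifolds and quasi-ample line bundles}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{31} (1985).

\bibitem[He]{He} D. Hensley, \emph{Lattice vertex polytopes with interior lattice points}, Pacific J. Math. \textbf{105} (1983).

\bibitem[Ho]{Ho} D. Holmes, \emph{Hamiltonian GKM spaces via Gromov--Witten theory}, arXiv:2611.14020.

\bibitem[JT]{JT} D. Jang and S. Tolman, \emph{Hamiltonian circle actions on eight dimensional manifolds with minimal fixed sets}, Transform. Groups \textbf{22} (2017); arXiv:1408.6580.

\bibitem[Ki]{Ki} F. Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press, 1984.

\bibitem[KMM]{KMM} J. Koll\'ar, Y. Miyaoka and S. Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. \textbf{36} (1992).

\bibitem[KSZ]{KSZ} P. Konstantis, S. Sabatini and L. Zoller, \emph{Finiteness and boundedness of positive monotone Hamiltonian GKM$_3$ spaces}, arXiv:2606.28768.

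\bibitem[LZ]{LZ} J. Lagarias and G. Ziegler, \emph{Bounds for lattice polytopes containing a fixed number of interior points in a sublattice}, Canad. J. Math. \textbf{43} (1991).

\bibitem[La]{La} J. Lawrence, \emph{Finite unions of closed subgroups of the $n$-dimensional torus}, in: Applied geometry and discrete mathematics, DIMACS Ser. \textbf{4}, Amer. Math. Soc., 1991.

\bibitem[MSS]{MSS} C. Y. Mak, S. Seyfaddini and I. Smith, \emph{Orbifold Hamiltonian Floer theory for global quotients}, arXiv:2502.11290.

\bibitem[MS]{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second edition, Amer. Math. Soc., 2012.

\bibitem[MT]{MT} D. McDuff and S. Tolman, \emph{Topological properties of Hamiltonian circle actions}, Int. Math. Res. Pap. (2006).

\bibitem[RZ]{RZ} A. Ritter and F. \v{Z}ivanovi\'c, \emph{Filtrations on quantum cohomology from the Floer theory of $\C^*$-actions}, arXiv:2304.13026.

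\bibitem[SZ]{SZ} D. Salamon and E. Zehnder, \emph{Morse theory for periodic solutions of Hamiltonian systems and the Maslov index}, Comm. Pure Appl. Math. \textbf{45} (1992).

\bibitem[Se]{Se} P. Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. \textbf{7} (1997).

\bibitem[T]{T} S. Tolman, \emph{On a symplectic generalization of Petrie's conjecture}, Trans. Amer. Math. Soc. \textbf{362} (2010).

\bibitem[TW]{TW} H.-H. Tseng and D. Wang, \emph{Seidel representation for symplectic orbifolds}, arXiv:1207.4246.

\end{thebibliography}

\end{document}
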